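\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\kk}{{\sf k}}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\tq}{\widetilde{q}}
\newcommand{\Hb}{{\rm H}_{\rm b}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We prove that a finite dimensional pointed Hopf algebra with abelian group of
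grouplikes, over an algebraically closed field whose characteristic $p$ does not
divide its dimension, is a cocycle deformation of the Radford biproduct of a
Nichols algebra. Up to cocycle deformation, such Hopf algebras are therefore
classified exactly as over the complex numbers. When $p\geq5$ is allowed to divide
the dimension and the group has order prime to $6$, we show that the grouplike and
skew-primitive elements generate a Hopf subalgebra of $p$-power index. Both results
come from a study of the third bialgebra cohomology under the Weyl groupoid, which
needs no presentation of the Nichols algebra.
\end{abstract}

\title[Pointed Hopf algebras in positive characteristic]
{Generation and lifting of pointed Hopf algebras in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Andruskiewitsch and Schneider \cite{AS02,AS} divided the classification of finite
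dimensional pointed Hopf algebras into three problems: find the finite dimensional
Nichols algebras, prove generation by grouplike and skew-primitive elements, and
find all liftings. For abelian groups in characteristic $0$, these were solved by
Heckenberger \cite{H09}, by Angiono \cite{An}, and by Angiono and Garc\'ia Iglesias
\cite{AG19}. The outcome is that every such Hopf algebra is a cocycle deformation of
a biproduct $\B(V)\#\kk G$. In this paper we prove the same statement in every
characteristic that does not divide the dimension. For groups of order prime to $6$,
in characteristic at least $5$, we also find what replaces generation in degree one
when the characteristic does divide the dimension.

Characteristic $p$ allows many more pointed Hopf algebras. There are restricted
enveloping algebras and higher Frobenius kernels, the rank one algebras of
Scherotzke \cite{Sc}, the Nichols algebras of Jordan type discovered by Cibils, Lauve,
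and Witherspoon \cite{CLW}, and the families built on these by Andruskiewitsch,
Angiono, and Heckenberger \cite{AAH}. The new features in these examples all come
with a factor of $p$ in the dimension, and one may ask whether this is forced.

The closest earlier work is that of Xiong \cite{X}, who studies this question by
reduction from characteristic $0$. For Hopf algebras of dimension prime to $p$,
Xiong proves generation in degree one over abelian groups and over groups of odd
order, and the cocycle deformation property over abelian groups of odd order. Each
result excludes a finite set of primes that depends on the group (and, for abelian
groups of even order, on the rank). The difficulty is that the proofs in
\cite{An,AG19} examine an explicit list of defining relations one at a time, while
further defining relations may be needed modulo $p$. Our method only looks at
relations of the forms $x_i^N$ and $(\ad x_i)^n(x_j)$, and it has no exceptional
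primes. It combines two familiar tools: bialgebra cohomology, applied to liftings in
\cite{MW,AKM}, and the Lusztig isomorphisms of \cite{H10}, which Angiono \cite{An}
used to transport relations.

In Section \ref{prelim} we recall these tools. In Section \ref{vanishing} we prove
that the third bialgebra cohomology of $\B(V)\#\kk G$ is zero when $G$ is abelian and
the dimension is prime to $p$ (Theorem \ref{H3}). The idea is to follow a cohomology
class along a chain of reflections. At some step the height of its degree changes
sign, and at that step the degree involves at most three simple roots.

In Section \ref{generation} we consider a finite dimensional pointed Hopf algebra $H$
with group of grouplikes $G$. We show that $H$ is generated by grouplike and
skew-primitive elements if $G$ is abelian and $p\nmid\dim H/|G|$, or if $|G|$ is odd
and $p\nmid\dim H$ (Theorem \ref{degree-one}). We then drop all conditions on $\dim H$.
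If $p\geq5$ and $G$ is abelian of order prime to $6$, the diagram of $H$ has a normal
Nichols subalgebra of finite Cartan type whose quotient has $p$-power dimension
(Theorem \ref{frobenius}). Here $p$ may divide $|G|$, so Jordan blocks are allowed.

In Section \ref{lifting} we prove that $H$ is a cocycle deformation of $\B(V)\#\kk G$
whenever $G$ is abelian and $p\nmid\dim H$ (Theorem \ref{cocycle}), and we deduce the
classification (Corollary \ref{classification}). The proofs also work in characteristic
$0$, where they give a short route to the two theorems of \cite{An,AG19} quoted above.

\section{Nichols algebras, reflections and bialgebra cohomology}\label{prelim}

Let $\kk$ be an algebraically closed field of characteristic $p\geq0$. If $p=0$, every
positive integer counts as prime to $p$. Our general references are \cite{AS02,HS}.

Let $H$ be a finite dimensional pointed Hopf algebra with group of grouplikes $G$. The
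graded Hopf algebra of its coradical filtration is a biproduct $\gr H=R\#\kk G$. The
{\em diagram} $R=\bigoplus_{n\geq0}R(n)$ is a connected graded Hopf algebra in the
category of Yetter--Drinfeld modules over $\kk G$, and its space of primitive elements
is the {\em infinitesimal braiding} $V=R(1)$. The iterated coproducts
$R(n)\to V^{\ot n}$ embed $R$ in the quantum shuffle algebra of $V$; in the language of
\cite{CLW,vOZ}, they embed $\gr H$ in a Hopf quiver algebra. The subalgebra generated by
$V$ is the Nichols algebra $\B(V)$. If $R=\B(V)$, then $H$ is generated by grouplike and
skew-primitive elements. We write $\supp V=\{g\in G\mid V_g\neq0\}$.

Let $\Gamma$ be a finite abelian group of order prime to $p$. A finite dimensional
Yetter--Drinfeld module $V$ over $\kk\Gamma$ has a basis $x_1,\dots,x_\theta$, where
$x_i$ has degree $g_i\in\Gamma$ and $\Gamma$ acts on $x_i$ by a character $\chi_i$. Let
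$\Pi_0=(\alpha_1,\dots,\alpha_\theta)$ be the standard basis of $\Z^\theta$, and grade
$\B(V)\#\kk\Gamma$ by $\deg x_i=\alpha_i$ and $\deg\Gamma=0$. Let $q$ be the
bicharacter on $\Z^\theta$ with $q(\alpha_i,\alpha_j)=\chi_j(g_i)$, and put
\[
 Q(\alpha)=q(\alpha,\alpha),\qquad \tq(\alpha,\beta)=q(\alpha,\beta)q(\beta,\alpha).
\]
Let $N_\alpha$ be the order of $Q(\alpha)$ if $Q(\alpha)\neq1$. If $Q(\alpha)=1$, let
$N_\alpha$ be $p$, or $\infty$ when $p=0$.

For an ordered basis $\Pi=(\beta_1,\dots,\beta_\theta)$ of $\Z^\theta$, let $\B_\Pi$ be
the Nichols algebra with braiding matrix $(q(\beta_i,\beta_j))$, graded so that its
$i$th generator has degree $\beta_i$. The {\em height} of a vector at $\Pi$ is the sum
of its coordinates in $\Pi$. For $j\neq i$ set
\begin{equation}\label{mij}
 m_{ij}=\min\{m\geq0\mid Q(\beta_i)^m\,\tq(\beta_i,\beta_j)=1\ \mbox{ or }\
 m=N_{\beta_i}-1\}.
\end{equation}
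The {\em reflection} of $\Pi$ at $i$ replaces $\beta_i$ by $-\beta_i$ and each other
$\beta_j$ by $\beta_j+m_{ij}\beta_i$. Reflecting twice at $i$ returns $\Pi$. Let $\X$
be the set of bases reached from $\Pi_0$ by reflections. The members of these bases are
the {\em roots}.

The following facts hold in every characteristic; see \cite{H06} and
\cite[Ch.~15]{HS}. The algebra $\B(V)$ is finite dimensional if and only if the set of
roots is finite and $N_\beta<\infty$ for each root $\beta$. In that case
\begin{equation}\label{dimension}
 \dim\B_\Pi=\dim\B(V)=\prod_{\beta}N_\beta\qquad(\Pi\in\X),
\end{equation}
where $\beta$ runs over the positive roots, and some member of $\X$ is a reordering of
$-\Pi_0$.

\begin{defn}
We call $V$ {\em nonmodular} if $\dim\B(V)$ is finite and prime to $p$; equivalently,
if the set of roots is finite and $Q(\beta)\neq1$ for each root $\beta$.
\end{defn}

\begin{remark}\label{transfer}
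Fix an embedding $\iota$ of the group of roots of unity of $\kk$ into $\C^\times$, and
let $V_\C$ be the complex Yetter--Drinfeld module given by the pairs
$(g_i,\iota\chi_i)$. When $Q(\beta_i)\neq1$, the integers \eqref{mij} are unchanged by
$\iota$. Hence $V$ is nonmodular if and only if $\B(V_\C)$ is finite dimensional.
\end{remark}

Our proofs use Heckenberger's list \cite{H09} only through the next lemma. It is
established in the proof of \cite[Prop.~2.1]{AG11}; see also \cite[\S6]{AKM}.

\begin{lemma}[Angiono--Garc\'ia Iglesias]\label{serre}
Let $\xi,r\in\C^\times$ and $m\geq0$, with $\xi^n\neq1$ for $1\leq n\leq m+1$. A complex
Nichols algebra of diagonal type and rank three is infinite dimensional if its braiding
matrix satisfies
\begin{gather*}
 q_{11}=\xi,\qquad q_{22}=r,\qquad q_{33}=\xi^{m+1}r,\\
 q_{12}q_{21}=\xi^{-m},\qquad q_{13}q_{31}=\xi^{m+2},\qquad
 q_{23}q_{32}=\xi^{-m(m+1)}r^2.
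\end{gather*}
\end{lemma}

Reflections are realized by isomorphisms of doubles. For $\Pi\in\X$, let $U_\Pi$ be the
algebra of \cite{H10} with triangular decomposition
$\B_\Pi\ot\kk[K_i^{\pm1},L_i^{\pm1}]\ot\B_\Pi^-$. Here $\B_\Pi$ is generated by
$E_1,\dots,E_\theta$, the algebra $\B_\Pi^-$ is anti-isomorphic to it by
$E_i\mapsto F_i$, and
\begin{gather*}
 K_iE_jK_i^{-1}=q(\beta_i,\beta_j)E_j,\qquad
 L_iE_jL_i^{-1}=q(\beta_j,\beta_i)^{-1}E_j,\\
 E_iF_j-F_jE_i=\delta_{ij}(K_i-L_i).
\end{gather*}
The elements $K_i,L_i$ act on $F_j$ by the inverse scalars. We grade $U_\Pi$ by
$\deg E_i=\beta_i=-\deg F_i$ and $\deg K_i=\deg L_i=0$.

\begin{thm}[{Heckenberger \cite[Thm.~6.11]{H10}}]\label{lusztig}
If $\Pi'$ is a reflection of $\Pi$, there is an isomorphism of $\Z^\theta$-graded
algebras $U_\Pi\to U_{\Pi'}$ that carries the group generated by the $K_i,L_i$ onto the
corresponding group of $U_{\Pi'}$.
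\end{thm}

Finally, let $A$ be any finite dimensional Hopf algebra. Its {\em bialgebra cohomology}
$\Hb^*(A)$ is the total cohomology of the Gerstenhaber--Schack bicomplex \cite{GS}
\[
 C^{a,b}=\Hom_\kk(A^{\ot a},A^{\ot b})\quad(a,b\geq0),\qquad
 \partial=\partial^h+(-1)^a\partial^c,
\]
where $\partial^h$ and $\partial^c$ are the Hochschild and Cartier differentials. We
follow the conventions of \cite[\S2]{AKM} and always use normalized cochains. We stress
that the two edges $a=0$ and $b=0$ are included. By Taillefer \cite{Ta}, $\Hb^*(A)$ is
$\Ext^*(A,A)$ in the category of Hopf bimodules, that is,
\begin{equation}\label{double}
 \Hb^*(A)\cong\Ext^*_{D(A)}(\kk,\kk),
\end{equation}
where $D(A)$ is the Drinfeld double. This isomorphism commutes with Hopf automorphisms
of $A$, so it respects $\Z^\theta$-gradings.

Suppose $A$ is $\Z$-graded. A {\em deformation} of $A$ is a Hopf algebra structure
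\[
 m+m_1+m_2+\cdots,\qquad \Delta+\Delta_1+\Delta_2+\cdots
\]
on the vector space $A$, with the same unit and counit, where $m_n$ and $\Delta_n$ have
degree $-n$. A filtered Hopf algebra with associated graded Hopf algebra $A$ becomes a
deformation of $A$ once the filtration is split. The part of degree $-n$ of the
bialgebra axioms expresses $\partial(m_n,\Delta_n)$ in terms of $m$, $\Delta$ and the
$m_j,\Delta_j$ with $j<n$. If $h\in C^{1,1}$ has degree $-n$, transporting the structure
along $\id+h$ fixes these earlier terms and subtracts $\partial h$ from
$(m_n,\Delta_n)$.

\section{A vanishing theorem in arbitrary characteristic}\label{vanishing}

\begin{thm}\label{H3}
Let $G$ be a finite group, and let $V$ be a Yetter--Drinfeld module over $\kk G$ whose
support generates an abelian subgroup. If $A=\B(V)\#\kk G$ has finite dimension prime to
$p$, then $\Hb^3(A)=0$.
\end{thm}

Until part (iii) below, we work over an abelian group $\Gamma$ of order prime to $p$, in
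the notation of Section \ref{prelim}, and assume $\dim\B(V)<\infty$. For $\Pi\in\X$, let
$T_n(\Pi)\subset\Z^\theta$ be the set of degrees in which $\Tor_n^{\B_\Pi}(\kk,\kk)$ is
nonzero. Thus $T_0(\Pi)=\{0\}$, $T_1(\Pi)=\Pi$, and $T_2(\Pi)$ is the set of degrees of
minimal relations. By the bar complex, an element of $T_n(\Pi)$ has nonnegative
coordinates and height at least $n$ at $\Pi$.

The proof has three parts. The first two will be used again in Section
\ref{generation}.
\begin{enumerate}
\item[(i)] If $\Hb^3(\B(V)\#\kk\Gamma)$ is nonzero in degree $\gamma$, then
$q(\gamma,-)=q(-,\gamma)=1$, and for each $\Pi\in\X$ there are $a,b$ with $a+b=3$ and
$\gamma\in T_a(\Pi)-T_b(\Pi)$.

\item[(ii)] Let $V$ be nonmodular, and let $\gamma\in\Z^\theta$ satisfy $Q(\gamma)=1$
and $\tq(\gamma,-)=1$. Suppose that for each $\Pi\in\X$ there are $a,b$ with $a+b\leq3$
and $\gamma\in T_a(\Pi)-T_b(\Pi)$. Then $\gamma$ is zero, or a difference of two members
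of some $\Pi\in\X$, or an integer multiple of $N_\beta\beta$ for some root $\beta$.

\item[(iii)] Statements (i) and (ii) imply the theorem.
\end{enumerate}

\begin{proof}[Proof of (i)]
The double $D$ of $\B(V)\#\kk\Gamma$ has a triangular decomposition
$\B_{\Pi_0}\ot\kk[\Gamma\times\widehat\Gamma]\ot\B_{\Pi_0}^-$, and there is a graded
algebra map $U_{\Pi_0}\to D$ which is the identity on the outer factors and sends
$K_i,L_i$ into $\Gamma\times\widehat\Gamma$. Let $u$ be its image, and let $\Lambda$ be
the group generated by the images of the $K_i,L_i$. Then $D$ is a crossed product of $u$
with $(\Gamma\times\widehat\Gamma)/\Lambda$, a group of order prime to $p$. Hence
restriction embeds $\Ext_D^*(\kk,\kk)$ in $\Ext^*_u(\kk,\kk)$. The assertion is
unchanged by $\gamma\mapsto-\gamma$, so by \eqref{double} we may assume that
$\Tor_3^u(\kk,\kk)$ is nonzero in degree $\gamma$.

The algebra $u$ is obtained from $U_{\Pi_0}$ by setting equal to $1$ a subgroup of
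$\langle K_i,L_i\rangle$ which is central in $U_{\Pi_0}$. By Theorem \ref{lusztig}, it is
obtained in the same way from $U_\Pi$ for each $\Pi\in\X$. So
$u=\B_\Pi\ot\kk\Lambda\ot\B_\Pi^-$. The augmentation of $u$ is trivial on $\Lambda$, and
it kills the new generators $E_i,F_i$, since they have nonzero degree.

Filter $u$ by the total number of factors $E_i$ and $F_i$. These generators commute
with one another in the sense that $E_iF_j=F_jE_i$ in $\gr u$, so
$\gr u=(\B_\Pi\ot\B_\Pi^-)\#\kk\Lambda$. As $|\Lambda|$ is prime to $p$,
\[
 \Tor_3^{\gr u}(\kk,\kk)\cong\bigoplus_{a+b=3}
 \Bigl(\Tor_a^{\B_\Pi}(\kk,\kk)\ot\Tor_b^{\B_\Pi^-}(\kk,\kk)\Bigr)^\Lambda .
\]
The filtration is finite and consists of $\Z^\theta$-graded subspaces, so the left side
is nonzero in degree $\gamma$. The degrees of $\Tor_b^{\B_\Pi^-}(\kk,\kk)$ form the set
$-T_b(\Pi)$. In degree $\gamma$, the elements $K_i$ and $L_i$ act by
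$q(\beta_i,\gamma)$ and $q(\gamma,\beta_i)^{-1}$. Both assertions follow.
\end{proof}

For part (ii) we need to know the sets $T_n(\Pi)$ only in the following small range.

\begin{lemma}\label{low}
Let $\Pi=(\beta_1,\dots,\beta_\theta)\in\X$, let $j\neq i$, and put $N=N_{\beta_i}$.
\begin{enumerate}
\item[(a)] If $n\beta_i\in T_2(\Pi)$, then $n=N$. If $n\beta_i\in T_3(\Pi)$, then
$n=N+1$.
\item[(b)] If $\beta_j+n\beta_i\in T_2(\Pi)$, then $n=m_{ij}+1<N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In degrees $n\beta_i$, the bar complex of $\B_\Pi$ is that of $\kk[E_i]/(E_i^N)$. This
gives (a). For (b), put $z_n=(\ad_cE_i)^n(E_j)$ and consider the sum of the components
of degree in $\beta_j+\Z\beta_i$. In the free algebra modulo $E_i^N$, this space has the
basis $E_i^nE_jE_i^l$ $(0\leq n,l<N)$, hence also the basis $z_nE_i^l$ $(0\leq n,l<N)$.
In $\B_\Pi$ we have $z_n=0$ for $n>m_{ij}$, and the $z_nE_i^l$ with $n\leq m_{ij}$ and
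$l<N$ are linearly independent \cite{H06}. So no further relation is needed if
$m_{ij}=N-1$, and otherwise the single relation $z_{m_{ij}+1}=0$ suffices.
\end{proof}

\begin{proof}[Proof of (ii)]
Assume that $\gamma$ is neither zero nor a difference of two members of a basis in $\X$.
Then $(a,b)$ is never $(0,0)$ or $(1,1)$. If $a>b$, then either $b=0$ or $(a,b)=(2,1)$,
and in both cases $\gamma$ has positive height at $\Pi$. If $a<b$, the same applies to
$-\gamma$. So the height of $\gamma$ is never zero, and the following holds for
$\delta=\gamma$ and for $\delta=-\gamma$:
\begin{equation}\label{shape}
 \parbox{0.8\textwidth}{If $\delta$ has positive height at $\Pi$ and its
 $\beta_k$-coordinate is negative, then $\delta+\beta_k\in T_2(\Pi)$. In particular,
 that coordinate is $-1$ and all others are nonnegative.}
\end{equation}

The heights of $\gamma$ at $\Pi_0$ and at $-\Pi_0$ have opposite signs. Hence there is
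$\Pi=(\beta_1,\dots,\beta_\theta)\in\X$, with reflection $\Pi'$ at some index $i$, such
that $\gamma$ has positive height at $\Pi$ and $-\gamma$ has positive height at $\Pi'$.
The coordinates of $\gamma$ other than the $i$th are the same in $\Pi$ and $\Pi'$. Apply
\eqref{shape} to $(\gamma,\Pi)$ and to $(-\gamma,\Pi')$. It follows that, modulo
$\Z\beta_i$, the vector $\gamma$ is one of
\[
 0,\qquad -\beta_k,\qquad \beta_j,\qquad \beta_j-\beta_k,
\]
where $i,j,k$ are distinct. Put $\xi=Q(\beta_i)\neq1$, and let $N$ be its order. By
hypothesis, adding $\gamma$ to an argument of $Q$ or $\tq$ does not change the value.

In the first case $\gamma=n\beta_i$, and we must show that $N\mid n$. Here $n>0$, and
$\gamma$ lies in $T_1(\Pi)$, $T_2(\Pi)$, $T_3(\Pi)$ or $T_2(\Pi)-\Pi$. We have
$\xi^{2n}=\tq(\gamma,\beta_i)=1$ and $\xi^{n^2}=Q(\gamma)=1$. The second equation rules
out $n\equiv\pm1\pmod N$. By Lemma \ref{low}, either $n=N$, or $n=m_{ij}+1<N$ for some
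$j$. In the latter case $\tq(\beta_i,\beta_j)=\xi^{1-n}$ by \eqref{mij}, so
$1=\tq(\gamma,\beta_j)=\xi^{n-n^2}=\xi^n$, which is impossible. Thus $\gamma=N\beta_i$,
as claimed.

In the second case, \eqref{shape} and Lemma \ref{low}(a) give
$\gamma=N\beta_i-\beta_k$. Then $Q(\beta_k)=Q(N\beta_i)=1$, whereas $V$ is nonmodular.
The third case is the second case for $(-\gamma,\Pi')$.

In the last case, \eqref{shape} and Lemma \ref{low}(b) give
$\gamma=\beta_j+(m+1)\beta_i-\beta_k$, where $m=m_{ij}<N-1$. By \eqref{mij},
$\tq(\beta_i,\beta_j)=\xi^{-m}$. Put $r=Q(\beta_j)$. Replacing $\beta_k$ by
$\beta_j+(m+1)\beta_i$, we compute
\[
 Q(\beta_k)=\xi^{m+1}r,\qquad \tq(\beta_i,\beta_k)=\xi^{m+2},\qquad
 \tq(\beta_j,\beta_k)=\xi^{-m(m+1)}r^2 .
\]
By Remark \ref{transfer} and \eqref{dimension}, the complex Nichols algebra with matrix
$(\iota q(\beta_s,\beta_t))$ is finite dimensional. So is its subalgebra on the vertices
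$i,j,k$, and this contradicts Lemma \ref{serre}.
\end{proof}

\begin{proof}[Proof of (iii)]
First let $G=\Gamma$ be abelian, and suppose $\Hb^3(A)$ is nonzero in degree $\gamma$. By
(i), at each $\Pi\in\X$ one of $\pm\gamma$ lies in $T_3(\Pi)\cup(T_2(\Pi)-\Pi)$, a set of
vectors of positive height. So the height of $\gamma$ is never zero, which excludes the
first two alternatives in (ii). Hence, after changing sign, $\gamma=n\beta_i$ for a
member $\beta_i$ of some $\Pi\in\X$, where $n$ is a positive multiple of
$N=N_{\beta_i}\geq2$. Then $\gamma\in T_3(\Pi)\cup(T_2(\Pi)-\Pi)$, and Lemma \ref{low}
gives $n=N+1$ or $n<N$. This is a contradiction.

In general, let $\Gamma$ be the abelian normal subgroup generated by $\supp V$, and put
$A_\Gamma=\B(V)\#\kk\Gamma$. Pull back the characteristic function of the identity along
$A\to\kk[G/\Gamma]$. This gives a central idempotent $e\in A^*\subset D(A)$ which acts as
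$1$ on $\kk$. The algebra $eD(A)=A_\Gamma^*\ot A$ is a crossed product of $D(A_\Gamma)$
with $G/\Gamma$. Since $|G/\Gamma|$ is prime to $p$, the space $\Ext^3_{D(A)}(\kk,\kk)$
embeds in $\Ext^3_{D(A_\Gamma)}(\kk,\kk)=0$.
\end{proof}

\section{Generation in degree one}\label{generation}

In this section $H$ is a finite dimensional pointed Hopf algebra, with group $G$,
diagram $R$ and infinitesimal braiding $V$.

\begin{thm}\label{degree-one}
Assume one of the following.
\begin{enumerate}
\item[(a)] The support of $V$ generates an abelian group, and $\dim R$ is prime to $p$.
\item[(b)] The group $G$ has odd order, and $\dim H$ is prime to $p$.
\end{enumerate}
Then $R=\B(V)$, so $H$ is generated by grouplike and skew-primitive elements.
\end{thm}

The conclusion fails for the dual of $\kk[x]/(x^{p^2})$ with $x$ primitive. The next
theorem says that, for abelian groups of order prime to $6$, failure is always by a power
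of $p$. For $G$ abelian, write $V=V'\oplus V''$, where $V''_g$ is the generalized
eigenspace of $g$ on $V_g$ for the eigenvalue $1$, and $V'_g$ is the sum of the other
generalized eigenspaces. Both summands are Yetter--Drinfeld submodules. The Jordan blocks
of \cite{CLW} belong to $V''$.

\begin{thm}\label{frobenius}
Assume that $p\geq5$ and that $G$ is abelian of order prime to $6$. Then $V'$ is of
diagonal type, nonmodular, and of finite Cartan type. The left ideal $RV'$ is a Hopf ideal
of $R$. The quotient $\overline R=R/RV'$ has dimension a power of $p$, the square of its
braiding is unipotent, and
\[
 \dim H=|G|\cdot\dim\B(V')\cdot\dim\overline R .
\]
In particular, the grouplike and skew-primitive elements generate a Hopf subalgebra of $H$
whose index is a power of $p$.
\end{thm}

We prove both theorems by degenerating $R$ to a Nichols algebra and then carrying a grading
of that Nichols algebra back to $R$. Degenerations of this kind were related to the
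generation problem by Meir \cite{Me}. Since several gradings appear together, we call the
original grading of $R$ the {\em weight}. Gradings are {\em compatible} if they have a
common refinement.

\begin{lemma}\label{carry}
Let $A$ be a finite dimensional Hopf algebra with compatible gradings by $\Z$, by $\Z^l$,
and by an abelian group $M$. Assume that the first coordinate of the $\Z^l$-grading, the
weight, is nonnegative, and that elements of weight $0$ have $\Z$-degree $0$. Assume also
that $\Hb^3(A)$ is concentrated in $M$-degree $0$.

Let $A'$ be a deformation of the $\Z$-graded Hopf algebra $A$ which preserves the
$\Z^l$-grading. Then $A'$ has a Hopf algebra grading by $\Z^l\times M$, refining its
$\Z^l$-grading, with the same graded dimensions as $A$. For this grading, $\Hb^3(A')$ is
concentrated in $M$-degree $0$.
\end{lemma}

\begin{proof}
Suppose the terms $m_j,\Delta_j$ of $A'$ have $M$-degree $0$ for all $j<n$. Then
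$\partial(m_n,\Delta_n)$ has $M$-degree $0$. So the sum $z$ of the components of
$(m_n,\Delta_n)$ of nonzero $M$-degree is a cocycle. By hypothesis it is the coboundary of
a $2$-cochain, which we may take of $\Z^l$-degree $0$ and $\Z$-degree $-n$. A cochain of
weight $0$ in $C^{2,0}$ or $C^{0,2}$ involves only the weight $0$ part of $A$, so it has
$\Z$-degree $0$. Hence $z=\partial h$ with $h\in C^{1,1}$, and transport along $\id+h$
removes $z$.

After finitely many steps, all structure maps of $A'$ preserve the $M$-grading. The
bicomplex of $A'$ is then a filtered complex of $M$-graded spaces whose associated graded
complex is that of $A$. This gives the last assertion.
\end{proof}

\begin{prop}\label{shadow}
Assume that $G=\Gamma$ is abelian of order prime to $p$. There is a Yetter--Drinfeld module
$W=\kk x_1\oplus\dots\oplus\kk x_\theta$ over $\kk\Gamma$, with each $x_i$ assigned a
positive weight, that has the following properties.
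\begin{enumerate}
\item[(a)] $R\cong\B(W)$ as Yetter--Drinfeld modules graded by weight.
\item[(b)] Let $M$ be a quotient of $\Z^\theta$ in which all degrees of
$\Hb^3(\B(W)\#\kk\Gamma)$ become zero. Then $M$ is generated by the images of those
$\alpha_i$ for which $x_i$ has weight $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $R_0=R$ and $R_j=\gr R_{j-1}$, using the powers of the augmentation ideal when $j$ is
odd and the coradical filtration when $j$ is even. Each $R_j$ is a braided Hopf algebra
which keeps all earlier gradings and acquires a new one. Let $W_j\subset R_j$ be the part
of degree one for the new grading.

If $j$ is odd, then $W_j$ generates $R_j$ and lies in its space of primitive elements,
which has dimension $\dim W_{j+1}$. If $j\geq2$ is even, then $W_j$ is the space of
primitive elements of $R_j$ and embeds in $R_j^+/(R_j^+)^2=W_{j+1}$. In both cases
$\dim W_j\leq\dim W_{j+1}$, and equality means that $R_j=\B(W_j)$. So $R_l=\B(W)$ for some
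$l$, with $W=W_l$. Choose the $x_i$ homogeneous for all the gradings. Then (a) holds.

For (b), put $A_j=R_j\#\kk\Gamma$. Then $A_{j-1}$ is a deformation of $A_j$ for the newest
grading (taken with the opposite sign when $j$ is odd), and it preserves the earlier
gradings. The $M$-grading of $A_l$ is compatible with all of them. Applying Lemma
\ref{carry} $l$ times, we obtain a grading of $A_0=R\#\kk\Gamma$ by weight and by $M$, with
the same graded dimensions as $\B(W)\#\kk\Gamma$. For $n\geq1$, the iterated coproduct
embeds the weight $n$ part of $A_0$ in the $n$th tensor power of the weight $1$ part. So
every $M$-degree that occurs, in particular the image of each $\alpha_i$, is a sum of
$M$-degrees that occur in weight $1$.
\end{proof}

We also need a way to remove the $p$-part of an abelian group $G$; compare
\cite[\S3]{AAH}. Let $\Gamma$ be the quotient of $G$ by its Sylow $p$-subgroup. Choose a
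complete flag of Yetter--Drinfeld submodules of $V$, and filter each $V^{\ot n}$ by the
sum of the indices. This makes the quantum shuffle algebra of $V$ a filtered braided Hopf
algebra, whose associated graded is the quantum shuffle algebra of $\gr V$. For the induced
filtration on $R$, we obtain a graded Hopf subalgebra $R^\flat$ of the latter, with
$R^\flat(1)=\gr V$. The Sylow $p$-subgroup acts trivially on $\gr V$, so we may regard
$R^\flat$ as a Hopf algebra over $\kk\Gamma$ with the same braiding. It is the diagram of
$R^\flat\#\kk\Gamma$, and its simple summands are the images of the composition factors
of~$R$.

\begin{proof}[Proof of Theorem \ref{degree-one}(a)]
Since $R(n)$ embeds in $V^{\ot n}$, we may replace $G$ by the abelian group generated by
$\supp V$. Apply Proposition \ref{shadow} to $R^\flat$. The dimension of $\B(W)$ is prime
to $p$, so by Theorem \ref{H3} we may take $M=\Z^\theta$. Hence every $x_i$ has weight
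$1$, and $W\cong\gr V$. Comparing dimensions gives $R^\flat=\B(\gr V)$. Thus $R^\flat$ is
generated in weight $1$, and then so is $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frobenius}]
Apply Proposition \ref{shadow} to $R^\flat$, and use the notation of Section \ref{prelim}
for $W$. The hypotheses give $N_\beta\geq5$ for all $\beta$.

We first describe $W$. Every finite Cartan graph has a point whose Cartan matrix is of
finite type \cite[Thm.~4.2]{HV2}. So for some $\Pi\in\X$, the integers $-m_{ij}$ are the
off-diagonal entries of a Cartan matrix of finite type. Then
$m_{ij}\leq3<N_{\beta_i}-1$, and \eqref{mij} gives
\begin{equation}\label{cartan}
 \tq(\beta_i,\beta_j)=Q(\beta_i)^{-m_{ij}}\qquad(i\neq j).
\end{equation}
Under \eqref{cartan}, a reflection changes none of the scalars $Q(\beta_i)$,
$\tq(\beta_i,\beta_j)$. Hence \eqref{cartan} holds at every member of $\X$, with the same
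$m_{ij}$ and the same $N_i=N_{\beta_i}$. Let $I=\{i\mid Q(\alpha_i)\neq1\}$, and write
$W=W'\oplus W''$, where $W'$ is spanned by the $x_i$ with $i\in I$. By \eqref{cartan},
$\tq(\alpha_i,-)=1$ for $i\notin I$. Therefore $\B(W)$ is the braided tensor product of
$\B(W')$ and $\B(W'')$, the module $W'$ is nonmodular of finite Cartan type, and
$\dim\B(W'')=p^{\dim W''}$.

Next we show that Proposition \ref{shadow}(b) applies to
\[
 M=\Z^I/L,\qquad L=\bigoplus_{i\in I}\Z N_i\alpha_i,
\]
where $\Z^\theta\to\Z^I$ is the coordinate projection. By \eqref{cartan},
$Q(\beta_i)^{m_{ij}N_j}=Q(\beta_j)^{m_{ji}N_j}=1$ for distinct $i,j\in I$, so
$N_i\mid m_{ij}N_j$. It follows that the lattice spanned by the $N_i\beta_i$ $(i\in I)$ is
unchanged by reflections. So $L$ contains $N_\beta\beta$ for every root $\beta$ of $W'$.

Let $\gamma$ be a degree of $\Hb^3(\B(W)\#\kk\Gamma)$, and let $\gamma'$ be its projection
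to $\Z^I$. We use statements (i) and (ii) of Section \ref{vanishing}. By (i) and the
description of $W''$, we have $Q(\gamma')=1$ and $\tq(\gamma',-)=1$. Reflections at indices
in $I$ fix the $\alpha_i$ with $i\notin I$. By (i) and the K\"unneth formula for the braided
tensor product, $\gamma'$ therefore satisfies the hypothesis of (ii) for $W'$. If
$\gamma'=\beta_j-\beta_k$ with $j\neq k$, then
$\tq(\beta_j,\beta_k)=Q(\beta_j)^2=Q(\beta_k)^2$. This gives $m_{jk}=N_j-2\geq3$ and
$m_{kj}\geq3$, which is impossible in finite type. The other alternatives in (ii) give
$\gamma'\in L$, as required.

The group $M=\bigoplus_{i\in I}\Z/N_i\Z$ is not generated by a proper subset of its standard
generators. So $x_i$ has weight $1$ for every $i\in I$, and $W'\cong\gr V'$. By the
computation just made, no two of the summands $\kk x_i$ $(i\in I)$ are isomorphic. Hence the
composition factors of $V'$ are pairwise nonisomorphic. As $G$ is abelian, $V'$ is their
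direct sum, and it has the same braiding matrix as $W'$.

Finally, the connected graded Hopf algebra $R$ is free as a right module over its Hopf
subalgebra $\B(V')$. This gives the formula for $\dim H$. Taking classes of composition
factors, as power series in the weight over the Grothendieck ring of Yetter--Drinfeld
modules over $\kk\Gamma$, it also gives
\[
 [\overline R]\,[\B(W')]=[R^\flat]=[\B(W'')]\,[\B(W')].
\]
The series $[\B(W')]$ is invertible, so $[\overline R]=[\B(W'')]$. Thus $\overline R$ has
$p$-power dimension and the square of its braiding is unipotent. Consider the operator
$v\mapsto g\cdot v$ (for $v$ of degree $g$), which commutes with all Yetter--Drinfeld
morphisms. Its only eigenvalue on $\overline R$ is $1$. Its eigenvalues on
$V'\ot\overline R$ are the $Q(\alpha_i)\neq1$ with $i\in I$. So left multiplication
$V'\ot\overline R\to\overline R$ is zero, that is, $V'R\subseteq RV'$. Therefore $RV'$ is a
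two-sided ideal generated by primitive elements, hence a Hopf ideal.

The Hopf subalgebra of $H$ generated by the grouplike and skew-primitive elements has
associated graded Hopf algebra containing $\B(V')\#\kk G$. By the Nichols--Zoeller theorem,
its index divides $\dim\overline R$.
\end{proof}

\begin{remark}
Neither $2$ nor $3$ can be allowed to divide $|G|$ in Theorem \ref{frobenius}. Let $\zeta$
have order $2$ or $3$, and let $Y=\kk x\oplus\kk x'$ have braiding $\zeta$ times the flip.
Then $\B(Y)$ has dimension $4$ or $27$, respectively. Let a primitive element $y$ act on it
by the derivation $x\mapsto x'\mapsto0$. The braided Hopf algebra $\B(Y)\#\kk[y]/(y^p)$ is
generated by $x$ and $y$, whose Nichols algebra has dimension $2p$ or $3p$. In the graded
dual, the primitive elements therefore generate a subalgebra of index $2$ or $9$.
\end{remark}

It remains to treat groups of odd order. The reduction to the abelian case follows
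\cite{AHV} and \cite{X}. It rests on a consequence of the classification of Heckenberger and
Vendramin \cite[Thm.~2.1 and Table~1]{HV1}, valid in every characteristic. Let $Y_1,Y_2$ be
simple Yetter--Drinfeld modules over a nonabelian group generated by their supports. If
$\B(Y_1\oplus Y_2)$ is finite dimensional and $c^2\neq\id$ on $Y_1\ot Y_2$, then both modules
have dimension at most $4$, and one has dimension at most $2$.

\begin{lemma}\label{odd}
Let $G$ have odd order prime to $p$. Let $Y=Y'\oplus Y''$ be a Yetter--Drinfeld module whose
support generates $G$, with $\dim\B(Y)<\infty$. Suppose $Y'$ is simple and $X=\supp Y'$ is not
central. Then $X$ is a single conjugacy class of $\langle X\rangle$, and $c^2=\id$ on
$Y'\ot Y''$.
\end{lemma}

\begin{proof}
First, no pair $Y_1,Y_2$ as above exists over a subgroup of $G$. Indeed, simple modules have
odd dimension, so we could assume $\dim Y_1=1$ and $\dim Y_2\leq3$. Then $\supp Y_1$ is
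central. Each element of $\supp Y_2$ acts on that set by a permutation of odd order with a
fixed point, hence trivially. So the group would be abelian.

Next, distinct conjugacy classes in $\supp Y$ commute elementwise. If not, choose disjoint
subsets $X_1,X_2$ of $\supp Y$ which do not commute elementwise and are stable under
conjugation by $K=\langle X_1,X_2\rangle$, with $|X_1\cup X_2|$ minimal. By minimality each is
a conjugacy class of $K$. Simple submodules of $Y$ over $\kk K$ with these supports would form a
pair of the excluded kind.

It follows that each conjugacy class in $\supp Y$ is a single class of the subgroup it
generates. In particular, $\langle X\rangle$ is nonabelian. Let $Z$ be a simple summand of
$Y''$, and put $K=\langle X,\supp Z\rangle$. Over $\kk K$, all simple summands of $Y'$ have
support $X$, and all those of $Z$ have support $\supp Z$. By the first paragraph, $c^2=\id$ on
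$Y'\ot Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree-one}(b)]
We may assume that $\supp V$ generates $G$. The graded dual $S$ of $R$ is generated by
$Y=S(1)$, and it suffices to show that $S\to\B(Y)$ is injective. Write
$Y=Y_0\oplus Y_1\oplus\dots\oplus Y_t$, where $Y_0$ has central support and the other $Y_l$ are
simple with noncentral support. By Lemma \ref{odd}, $\B(Y)$ is the braided tensor product of
the $\B(Y_l)$. So it is defined by the relations of the factors, together with the braided
commutators between $Y_l$ and $Y_m$ for $l>m$. The relations of $\B(Y_0)$ hold in $S$, by part
(a) applied to the dual of the subalgebra generated by $Y_0$.

Suppose $S\to\B(Y)$ has a kernel, and let $n$ be its least degree. The kernel in degree $n$
consists of primitive elements. By the above, it contains a simple submodule $Z$ which is a
subquotient of $Y_l\ot Y_m$ or of $Y_l^{\ot n}$, for some $l\geq1$ and $m<l$. The Nichols
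algebra of $Y\oplus Z$ is finite dimensional, since $Y\oplus Z$ is a space of primitive
elements of $S$. By Lemma \ref{odd}, $c^2=\id$ on $Y_l\ot Z$. In particular, $\supp Z$
commutes with $X=\supp Y_l$.

In the first case, $\supp Z$ contains a product $gh$ with $g\in X$ and $h\in\supp Y_m$. Since
$h$ commutes with $X$, so does $g$. This is impossible, as $X$ is a class of $\langle X\rangle$
with more than one element. In the second case, $c^2=\id$ on $Y_l^{\ot n}\ot Z$, hence on
$Z\ot Z$. Choose $g\in\supp Z$ and an eigenvector $z\in Z_g$ of $g$. Its eigenvalue has square
$1$ and odd order, so $g\cdot z=z$. If $d$ is the least integer with $z^d=0$, then
$\Delta(z^d)=0$ shows that $d=0$ in $\kk$. But $\kk[z]\#\kk\langle g\rangle$ is a Hopf
subalgebra of $S\#\kk G$ whose dimension is a multiple of $d$. This contradicts the
Nichols--Zoeller theorem.
\end{proof}

\section{Lifting}\label{lifting}

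We now pass from $\gr H$ to $H$. Recall that a {\em cocycle deformation} of a Hopf algebra
keeps the coalgebra and replaces the product $m$ by $F*m*F^{-1}$, where $F$ is a normalized
convolution invertible bilinear form satisfying
\begin{equation}\label{two-cocycle}
 (\varepsilon\ot F)*F(\id\ot m)=(F\ot\varepsilon)*F(m\ot\id).
\end{equation}
Being isomorphic to a cocycle deformation is an equivalence relation.

\begin{thm}\label{cocycle}
Let $H$ be a pointed Hopf algebra of finite dimension prime to $p$, with group $G$ and
infinitesimal braiding $V$. Assume that $G$ is abelian, or more generally that $\supp V$
generates an abelian subgroup. Then $H$ is isomorphic to a cocycle deformation of
$\B(V)\#\kk G$.
\end{thm}

We build the cocycle one degree at a time. The approximations need not satisfy
\eqref{two-cocycle}, so we allow an associator at the intermediate stages. Similar gauge
arguments are used in \cite{EG,AAM}.

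\begin{proof}
By Theorem \ref{degree-one}, $H$ is a deformation of the nonnegatively graded Hopf algebra
$A=\B(V)\#\kk G$. By Theorem \ref{H3}, $\Hb^3(A)=0$.

Consider normalized coquasi-bialgebra structures $(m',\Delta',\varphi)$ on the space $A$, with
the given unit and counit. Thus $\Delta'$ is coassociative, $m'$ is a coalgebra map, and
$\varphi$ is an invertible trilinear form which satisfies the pentagon identity and
\[
 m'(\id\ot m')*\varphi=\varphi*m'(m'\ot\id).
\]
Any normalized invertible bilinear form $F$ twists such a structure into another one, with the
same coproduct, with product $F*m'*F^{-1}$, and with associator
\begin{equation}\label{twist}
 (\varepsilon\ot F)*F(\id\ot m')*\varphi*F^{-1}(m'\ot\id)*(F^{-1}\ot\varepsilon).
\end{equation}
Say that the structure has {\em order $n$} if
\[
 (m',\Delta',\varphi)=(m,\Delta,\varepsilon^{\ot3})+(\mu,\delta,\psi)
 +(\mbox{terms of degree}<-n),
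\]
where $\mu,\delta,\psi$ have degree $-n$. The Hopf algebra $H$, with trivial associator, has
order~$1$.

Take a structure of order $n\geq1$. In degree $-n$, the pentagon identity,
quasi-associativity, multiplicativity of $\Delta'$, and coassociativity read
\[
 \partial^h\psi=0,\qquad \partial^h\mu+\partial^c\psi=0,\qquad
 \partial^h\delta+\partial^c\mu=0,\qquad \partial^c\delta=0.
\]
So $z=(-\psi,\mu,\delta)\in C^{3,0}\oplus C^{2,1}\oplus C^{1,2}$ is a $3$-cocycle, and hence
the coboundary of a cochain of degree $-n$. The space $C^{0,2}=A\ot A$ has no elements of
negative degree. Therefore $z=\partial f+\partial h$, with $f\in C^{2,0}$ and $h\in C^{1,1}$ of
degree $-n$.

The form $F=\varepsilon^{\ot2}+f$ is invertible, because $f$ is nilpotent under convolution.
Twisting by $F$ adds $f*m-m*f=-\partial^cf$ to $\mu$, and by \eqref{twist} it adds
$\partial^hf$ to $\psi$. So it subtracts $\partial f$ from $z$. Transport along $\id+h$
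subtracts $\partial h$. After both operations the structure has order $n+1$.

Since $A$ is finite dimensional, finitely many steps lead from $H$ to
$(m,\Delta,\varepsilon^{\ot3})$. A sequence of twists and transports amounts to one twist, by a
form $F$ on $H$, followed by one transport. The initial and final associators are trivial, so
\eqref{twist} says that $F$ satisfies \eqref{two-cocycle} on $H$. Hence $A$ is isomorphic to a
cocycle deformation of $H$, and the theorem follows.
\end{proof}

\begin{cor}\label{classification}
Let $\Gamma$ be a finite abelian group of order prime to $p$. The assignment
$\B(V)\#\kk\Gamma\mapsto\B(V_\C)\#\C\Gamma$ induces a dimension preserving bijection between
the cocycle deformation classes of
\begin{enumerate}
\item[(a)] pointed Hopf algebras over $\kk$ with group $\Gamma$ and finite dimension prime to
$p$, and
\item[(b)] finite dimensional pointed Hopf algebras over $\C$ with group $\Gamma$.
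\end{enumerate}
The modules $V$ that occur are those for which $V_\C$ has a finite dimensional Nichols algebra,
as listed in \cite{H09}.
\end{cor}

\begin{proof}
By Theorem \ref{cocycle}, over $\kk$ and over $\C$, each class contains a biproduct
$A=\B(V)\#\kk\Gamma$ with $V$ nonmodular. If we deform $A$ by $F$ and pass to the graded Hopf
algebra of the coradical filtration, only the restriction of $F$ to $\Gamma\times\Gamma$
survives. The result is the biproduct given by the pairs $(g_i,\chi_i\,\omega(-,g_i))$, where
$\omega(g,h)=F(g,h)F(h,g)^{-1}$. Every alternating bicharacter $\omega$ of $\Gamma$ arises in
this way. So two biproducts lie in the same class exactly when their multisets
$\{(g_i,\chi_i)\}$ are related by such an $\omega$ and an automorphism of $\Gamma$. This
relation is the same over $\kk$ and over $\C$. Remark \ref{transfer} and \eqref{dimension}
finish the proof.
\end{proof}

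\begin{remark}
The condition on $\dim H$ in Theorem \ref{cocycle} cannot be omitted, even for Hopf algebras
generated in degree one. With $x$ primitive, $\kk[x]/(x^p-x)$ is a lifting of $\kk[x]/(x^p)$,
while a cocycle does not change the product of a cocommutative Hopf algebra.
\end{remark}

Several problems remain open here. When $p$ divides the dimension, we have not classified the
quotients $\overline R$ in Theorem \ref{frobenius}, which include the diagrams of all finite
dimensional connected Hopf algebras, nor the liftings of $R\#\kk G$. When $p$ does not divide
the dimension, we do not know whether Theorem \ref{H3} holds without the assumption on the
support.

\end{document}
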